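\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\OO{{\mathcal O}}
\def\HH{{\mathcal H}}
\def\BB{{\mathcal B}}
\def\EE{{\mathcal E}}
\def\YY{{\mathcal Y}}
\def\VV{{\mathcal V}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\TT{{\mathbb T}}
\def\mm{{\mathfrak m}}
\def\tm{{\widetilde{\mathfrak m}}}
\def\tG{{\widetilde G}}
\def\tK{{\widetilde K}}
\def\tX{{\widetilde X}}
\def\tT{{\widetilde{\mathbb T}}}
\def\rhobar{{\overline{\rho}}}
\def\pibar{{\overline{\pi}}}
\def\GL{\operatorname{GL}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\Ind{\operatorname{Ind}}
\def\Frob{\operatorname{Frob}}
\def\St{\operatorname{St}}
\def\Jac{\operatorname{Jac}}
\def\diag{\operatorname{diag}}
\def\ad{\operatorname{ad}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

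\begin{document}
\title[The modified mod $p$ correspondence in torsion cohomology]
{The modified mod $p$ local Langlands correspondence in the torsion cohomology of $\GL_n$ over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F75 (Primary), 11F70, 11F80 (Secondary)}

\maketitle

We show that, at a place $v\nmid p$, the non-Eisenstein, decomposed generic mod $p$ cohomology of $\GL_n$ over a CM field $F$ containing an imaginary quadratic field is built from constituents of the representation that Emerton and Helm attach to the local Galois representation. Under a Taylor--Wiles hypothesis every such constituent occurs, at all but at most $n^2[F:\QQ]$ of the places prime to the level.

\section{Introduction}

Emerton and Helm~\cite{EH} attach to each $n$-dimensional mod $p$ representation $\rhobar$ of the Galois group of an $\ell$-adic field, $\ell\ne p$, a finite length representation $\pibar(\rhobar)$ of $\GL_n$ of that field. The motivation is global. By a theorem of Emerton~\cite{Em}, under hypotheses at $p$, a non-Eisenstein Hecke eigenspace in the mod $p$ cohomology of the modular tower is a tensor product of local factors, and the factor at $\ell$ is given by this correspondence. Helm~\cite{He1} completed its calculation for $n=2$ and odd $p$. He found that it sees much more than $\rhobar^{\rm ss}$; it can even see the class of an extension of a character by itself.

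The aim of this paper is to show that the same correspondence governs the cohomology of $\GL_n$ over a CM field, for every $n$ and in every degree. The difficulty is that the classes in question need not lift to characteristic zero.

Let $F$ be a CM field containing an imaginary quadratic field $F_0$, with totally real subfield $F^+$ and complex conjugation $c$. Let $n\ge2$ and put $d=n^2[F^+:\QQ]$. Let $\OO$ be the ring of integers of a large enough finite extension of $\QQ_p$, with residue field $k$. For a neat compact open subgroup $K=\prod K_w$ of $\GL_n(\widehat\OO_F)$, the space
$$X_K=\GL_n(F)\backslash\GL_n({\mathbb A}_F)/KK_\infty{\mathbb R}_{>0}$$
is a manifold of dimension $d-1$. Let $S$ be a finite set of finite places, containing those above $p$, outside which $K$ is maximal. Let $\TT^S$ be the spherical Hecke algebra over $\OO$ away from $S$, and for $w\notin S$ put $P_w(X)=\sum_i(-1)^iq_w^{i(i-1)/2}T_{w,i}X^i$.

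Let $\sigma$ be a finite-dimensional smooth representation of $K_p$ over $k$, and let $\mm\subset\TT^S$ be a maximal ideal with residue field $k$ such that $H^*(X_K,\sigma)_\mm\neq0$. Scholze~\cite{Sch} constructs a semisimple $\rhobar:G_F\to\GL_n(k)$ with $\det(1-X\rhobar(\Frob_w))\equiv P_w(X)$ for almost all $w$, where $\Frob_w$ is a geometric Frobenius. {\em We assume throughout that $\rhobar$ is absolutely irreducible and decomposed generic.} The second condition means that there is a prime $l\ne p$, totally split in $F$, such that at each place above $l$ the representation is unramified, with Frobenius eigenvalues satisfying $\alpha_i\ne l\alpha_j$ for $i\ne j$. We write $\rhobar_v$ for the restriction of $\rhobar$ to $G_{F_v}$.

For a finite set $T$ of places prime to $p$, the group $\prod_{v\in T}\GL_n(F_v)$ acts on
$$H(K^T,\sigma)=\varinjlim_{K'_T}H^*(X_{K^TK'_T},\sigma).$$
Here we omit the Hecke operators at $T$ and keep the symbol $\mm$. A {\em constituent} of a representation is an irreducible subquotient of its extension of scalars to $\overline k$. The eigenspace $H(K^T,\sigma)[\mm]$ and the localization $H(K^T,\sigma)_\mm$ have the same constituents.

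We recall the definition of the correspondence. For $\rho:G_{F_v}\to\GL_n(\overline\ZZ_p)$ with $v\nmid p$, let $\pi(\rho)$ be the Breuil--Schneider representation, a standard module with generic socle. We normalize it so that its Langlands quotient, twisted by $|\det|^{(1-n)/2}$, has parameter ${\rm WD}(\rho)^{F\text{-ss}}$. Then $\pibar(\rhobar_v)$ is the smallest essentially AIG representation that contains the reduction of the distinguished lattice in $\pi(\rho)$ for every lift $\rho$ of $\rhobar_v$ (\cite{EH}, Theorem 5.1.5). A finite length representation is {\em essentially AIG} if its socle is absolutely irreducible and generic and the quotient by the socle has no generic constituent. All constituents of $\pibar(\rhobar_v)$ have the supercuspidal support attached to $\rhobar_v^{\rm ss}$, but which ones occur depends on $\rhobar_v$ itself.

\begin{thm}\label{thm:intro}
Let $K$, $\sigma$ and $\mm$ be as above.
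\begin{enumerate}
\item For every $v\nmid p$, each constituent of $H(K^v,\sigma)[\mm]$ is a constituent of $\pibar(\rhobar_v)$.
\item Suppose that $p>n$, that $\zeta_p\notin F$, and that $\rhobar(G_{F(\zeta_p)})$ is adequate. There is a set $E$ of at most $n^2[F:\QQ]$ places such that, for every finite set $T$ disjoint from $S\cup E$, the representations
$$H(K^T,\sigma)[\mm]\qquad\text{and}\qquad\bigotimes_{v\in T}\pibar(\rhobar_v)$$
have the same set of constituents.
\end{enumerate}
\end{thm}

Adequacy is meant in the sense of~\cite{Tho}; for $p\ge2n+2$ it is equivalent to absolute irreducibility. Part (2) is a level raising theorem for torsion classes. It says that every constituent of the unramified principal series at $v$ occurs, with no change of weight or of level elsewhere. In particular the generic constituent occurs, even when it is cuspidal. We assume neither that $\mm$ comes from characteristic zero nor that cohomology vanishes in any range of degrees.

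Part (1) follows from a local-global compatibility in families, Theorem~\ref{thm:lattice}. When $K_p$ is small, torsion cohomology is a quotient of a lattice in a sum of spaces $\pi(\rho)^{K_v}$, as a module over both the lifting ring of $\rhobar_v$ and the full Hecke algebra at $v$. No nilpotent ideal intervenes. It follows that the Artin conductor of $\rhobar$ away from $p$ divides the level (Corollary~\ref{cor:conductor}). It also follows that the relation between extension classes found in~\cite{He1} holds in torsion cohomology, in a form valid for all $n$ (Theorem~\ref{thm:ext}).

The closest earlier result is that of Hevesi~\cite{Hev}, which extends Varma's theorem~\cite{Var} to torsion classes and builds on the special cases in~\cite{ACC} and~\cite{MT}. It needs no hypothesis on $\mm$. It is however a semisimple statement: it compares the Bernstein center with a Galois determinant, modulo a nilpotent ideal, at places whose residue characteristic splits in an imaginary quadratic subfield. In place of (1) it gives the supercuspidal support. The nilpotent ideal in Scholze's construction was bounded in~\cite{NT}, and removed for totally split $p$ in~\cite{CGH}. Level raising for torsion classes in $H_1$ for forms of $\GL_2$ is treated in~\cite{CV} by means of Ihara's lemma. For larger $n$, the automorphy lifting theorems of~\cite{CG} assume a vanishing conjecture, and those of~\cite{ACC} start from a class in characteristic zero.

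Our results fall short of Emerton's tensor factorization. We do not determine multiplicities, we prove no converse to (1) at places in $S$, and we cannot show that $E$ may be taken empty, as one expects.

In section 2 we lift torsion classes to the interior cohomology of $U(n,n)$, by a variant of the degree shifting of~\cite{ACC} and~\cite{CN}. Section 3 proves compatibility in families, and section 4 draws the consequences. Section 5 proves (2) by patching. A complex of bounded length has support of bounded codimension, however many places are framed, while each place at which a constituent is missing imposes an independent equation on that support.

\section{Lifting torsion classes}

In this section and the next we fix $m$ with $p^m\ge3$ and a nonzero quotient $\Lambda$ of $\OO/p^m$. We assume that $K_p$ consists of matrices congruent to $1$ modulo $p^m$, and that
$$H=H^*(X_K,\Lambda)_\mm$$
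is nonzero. Fix $v\nmid p$, lying over the place $\bar v$ of $F^+$. Until the end of section 3 we take $S$ to consist of all places above a finite set of primes, containing $v$ and the places ramified over $\QQ$.

Let $\tG$ be the quasi-split unitary group in $2n$ variables for $F/F^+$ and $P=M\ltimes U$ its Siegel parabolic. As in~\cite{ACC}, section 2.2, we identify $M$ with ${\rm Res}_{F/F^+}\GL_n$ by the lower right block. Let $\tK$ be the standard hyperspecial subgroup away from $S$. At $S$, let it be the product of $K_S$ with a principal congruence subgroup, deep enough that $\tK\cap M=K$. Then $\tK$ is neat, $\tK\cap P=K\ltimes K_U$, and $\tK_{\bar v}$ has an Iwahori decomposition with respect to $P$. The locally symmetric space $\tX_\tK$ has real dimension $2d$. We write $\tX^P_\tK$ for the stratum attached to $P$ in its Borel--Serre boundary $\partial\tX_\tK$.

For a representation $\rho$ of $G_F$ put $\rho'=\rho^{c,\vee}(1-2n)$. Let $P'_w$ be the polynomial with inverse roots $q_w^{2n-1}/\alpha$, where $\alpha$ runs over the inverse roots of $P_{w^c}$. The unnormalized Satake map $\tT^S\to\TT^S$ sends the Hecke polynomial of $\tG$ at $w$ to $P_wP'_w$. Let $\tm$ be the preimage of $\mm$.

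The group $M(F^+_{\bar v})$ is $\GL_n(F_v)$ or $\GL_n(F_v)\times\GL_n(F_{v^c})$. Let $\HH_M$ be its Hecke algebra over $\OO$ at level $K_{\bar v}$, and let $\HH_M^+$ be spanned by the double cosets that are positive with respect to $P$ and $\tK_{\bar v}$. Let $z$ be the scalar matrix $\varpi_v^{-1}\in\GL_n(F_v)$, with $\varpi_v$ a uniformizer, so that $\HH_M=\HH_M^+[z^{-1}]$. The map $[K_{\bar v}gK_{\bar v}]\mapsto\delta_P(g)[\tK_{\bar v}g\tK_{\bar v}]$ is an algebra homomorphism on $\HH_M^+$. For an admissible representation $\Pi_{\bar v}$ in characteristic zero it gives
\begin{equation}\label{eq:jacquet}
\Pi_{\bar v}^{\tK_{\bar v}}[z^{-1}]\cong\bigl((\Pi_{\bar v})_U\bigr)^{K_{\bar v}}
\end{equation}
as $\HH_M$-modules, the Jacquet module being unnormalized (\cite{BK}, sections 6 and 7; \cite{ACC}, section 2.1). Thus $\BB=\tT^S\otimes\HH_M^+$ acts on the cohomology of both $X_K$ and $\tX_\tK$.

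We use three known results. They also apply to the subgroups $\tK'$ obtained by shrinking $\tK$ at $p$.

\smallskip
(A) Since $\rhobar$ is absolutely irreducible, restriction from $\partial\tX_\tK$ to $\tX_\tK^P$ is an isomorphism on cohomology localized at $\tm$ (\cite{ACC}, Theorem 2.4.2).

\smallskip
(B) If $\rhobar\oplus\rhobar'$ is decomposed generic, then $H^i(\tX_\tK,k)_\tm=0$ for $i<d$ and $H_c^i(\tX_\tK,k)_\tm=0$ for $i>d$ (\cite{CS}; \cite{Kos}, Theorem 1.3; see also \cite{CN}, section 2.1).

\smallskip
(C) Fix $\overline\QQ_p\cong{\mathbb C}$ and an irreducible algebraic representation $V$ of ${\rm Res}_{F^+/\QQ}\tG$ with regular highest weight. The interior cohomology $H^*_!(\tX_\tK,V)$ is a finite sum of spaces $(\Pi^\infty)^\tK$, where $\Pi$ is a discrete automorphic representation with the infinitesimal character of $V^\vee$. Call such $\Pi$ {\em regular}. A regular $\Pi$ has a Galois representation $r_\Pi:G_F\to\GL_{2n}(\overline\QQ_p)$ matching its Hecke polynomials. The component $\Pi_{\bar v}$ is tempered, and ${\rm WD}(r_\Pi|_{G_{F_v}})^{F\text{-ss}}$ is the standard base change of its parameter, twisted by $|\cdot|^{(1-2n)/2}$.

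\smallskip
Indeed, no two entries of the infinitesimal character at an archimedean place differ by $1$, so the parameter of $\Pi$ in Mok's classification (\cite{Mok}, Theorems 2.5.1 and 2.5.2) is a sum of cuspidal representations. Theorems 1.1 and 1.2 of~\cite{Car} apply to character twists of these. The last results on which~\cite{Mok} was conditional are supplied by~\cite{AGIKMS} and~\cite{HD}. If the prime below $v$ splits in $F_0$, the base change of~\cite{Shi} can be used instead.

\begin{lemma}\label{lem:shift}
Each $H^i(X_K,\Lambda)$ is a $\BB$-subquotient of $H^d(\tX^P_\tK,\Lambda)$.
\end{lemma}
\begin{proof}
The locally symmetric space $Y$ of $P$ at level $K\ltimes K_U$ is open and closed in $\tX^P_\tK$. It is a bundle of $d$-dimensional tori over $X_K$. The double cosets defining $\BB$ have coset representatives in $P$, by the Iwasawa and Iwahori decompositions. So $\BB$ acts on $H^*(Y,\Lambda)$ through Hecke operators for $P$, and both restriction to $Y$ and pullback from $X_K$ are $\BB$-equivariant (\cite{ACC}, section 2.1).

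The group $K_{U,p}$ is isomorphic to $\ZZ_p^d$, and $K_p$ acts trivially on $K_{U,p}/p^m$. A basis of the homomorphisms $K_{U,p}\to\Lambda$ therefore extends to $K_p\ltimes K_{U,p}$. The tower of levels at $p$ is a torsor over $Y$ under this group, so we get classes $\xi_1,\dots,\xi_d\in H^1(Y,\Lambda)$. They restrict to a basis of $H^1$ on each fiber. Hecke correspondences away from $p$ preserve the torsor, so they commute with cup product with the $\xi_j$. By the Leray--Hirsch theorem, pullback followed by cup product with $\xi_1\cdots\xi_{d-i}$ embeds $H^i(X_K,\Lambda)$ in $H^d(Y,\Lambda)$.
\end{proof}

\begin{lemma}\label{lem:die}
If $\tK'$ is obtained by replacing $\tK_p$ by a small enough normal open subgroup, then $H^d(\tX^P_\tK,\Lambda)\to H^d(\tX^P_{\tK'},\Lambda)$ is zero.
\end{lemma}
\begin{proof}
Each of the finitely many components of $\tX^P_\tK$ is aspherical. Its fundamental group $\Gamma$ is an extension of a neat arithmetic subgroup $\Gamma_M$ of $\GL_n(F)$ by a lattice $\Gamma_U$. The components above it all correspond to one normal subgroup $\Gamma'$, and it suffices to show that $\varinjlim H^d(\Gamma',\Lambda)=0$. Consider the spectral sequence with terms $\varinjlim H^a(\Gamma'_M,H^b(\Gamma'_U,\Lambda))$. The terms with $b>0$ vanish, because the $\Gamma'_U$ shrink to zero $p$-adically. The term with $(a,b)=(d,0)$ vanishes because $\Gamma_M'$ acts freely and properly on a contractible manifold of dimension $d-1$.
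\end{proof}

\begin{prop}\label{prop:lift}
Suppose that $\rhobar\oplus\rhobar'$ is decomposed generic. There are regular $\Pi_1,\dots,\Pi_s$, unramified outside $S$ and with Hecke eigenvalues lifting $\tm$, such that $H$ is a quotient of a $\BB$-submodule
$$L\subset\bigoplus_j\Pi_{j,\bar v}^{\tK_{\bar v}}$$
that is finitely generated over $\OO$. Here $\tT^S$ acts on the $j$th summand through the eigenvalues of $\Pi_j$.
\end{prop}
\begin{proof}
We localize all cohomology at $\tm$. The conclusion passes to subquotients and finite sums. By (B), $H^d(\tX_\tK,\Lambda)$ surjects onto $H^d(\partial\tX_\tK,\Lambda)$. So by (A) and Lemma~\ref{lem:shift} it is enough to treat $H^d(\tX_\tK,\Lambda)$ in place of $H$.

Let $\VV$ be a $\tK_p$-stable $\OO$-lattice in $V$. Choose $\tK'$ as in Lemma~\ref{lem:die}, small enough to act trivially on $\VV\otimes\Lambda$. By (B) and the Hochschild--Serre spectral sequence we have injections
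$$H^d(\tX_\tK,\Lambda)\hookrightarrow H^d(\tX_{\tK'},\Lambda)\hookrightarrow H^d(\tX_{\tK'},\VV\otimes\Lambda).$$
By (A) and Lemma~\ref{lem:die}, the classes in the image vanish on the boundary, so they come from $H^d_c(\tX_{\tK'},\VV\otimes\Lambda)$. Since $H_c^{d+1}(\tX_{\tK'},\VV)=0$ by (B), they come from $H^d_c(\tX_{\tK'},\VV)$. Hence $H^d(\tX_\tK,\Lambda)$ is a subquotient of $H^d_!(\tX_{\tK'},\VV)$. This module is torsion free because $H^{d-1}(\tX_{\tK'},\VV\otimes k)=0$. Now apply (C).
\end{proof}

\section{Galois representations and lattices}

Let $\TT$ be the image of $\TT^S$ in $\End(H)$. We separate $\rhobar$ from $\rhobar'$ by twisting, as in section 5.3 of~\cite{Sch}. Twists are used to isolate part of a Jacquet module in~\cite{ACC} and~\cite{Hev}.

Let $k_0$ be a finite field containing the eigenvalues of $z$ on $H\otimes k$ and those of all elements of the image of $\rhobar$. Fix a prime $\nu>2n+[F:\QQ]$ not dividing $p|k_0^\times|$. We may assume $\mu_\nu\subset\OO$: the determinant constructed below takes values in the original $\TT$, and $H$ is a quotient of any extension of its scalars. The {\em type} of a $p$-adic unit is the $\nu$-primary part of its reduction in $\overline k^\times$. Elements of $k_0^\times$ and their square roots have type $1$.

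Let $\YY$ be the group of characters $G_\QQ\to\mu_\nu$ unramified at the primes below $S$. We restrict them to $G_F$. For $\chi\in\YY$, let $S_\chi$ be the union of $S$ and the places above the conductor of $\chi$. If $\chi\ne1$, it is ramified at some place of $F$ outside $S$. For each finite place $w$, some $\chi\in\YY$ is unramified at $w$ with $\chi(\Frob_w)\ne1$. Indeed, we can take a prime conductor congruent to $1$ modulo $\nu$, modulo which $q_w$ is not a $\nu$th power.

\begin{lemma}
For $\chi\ne1$ in $\YY$, the representation $\rhobar\chi\oplus\rhobar'\chi^{-1}$ is decomposed generic.
\end{lemma}
\begin{proof}
Whether a prime $l$ is generic for $\rhobar$ depends only on its Frobenius class in the Galois closure over $\QQ$ of $F(\rhobar,\zeta_p)$. The field cut out by $\chi$ is linearly disjoint from this field, by ramification. So there is a generic $l$ with $\chi(\Frob_l)\neq1$, and it is generic for $\rhobar'$ too. A ratio of eigenvalues from different summands has type $\chi(\Frob_l)^{\pm2}\ne1$, so it is not equal to $l$.
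\end{proof}

Let $H_\chi$ be $H$ with each Hecke operator $[KgK]$, at $\bar v$ or outside $S_\chi$, multiplied by $\chi(\det g)$. Multiplication by $\chi\circ\det$ embeds $H_\chi$ in the cohomology of a subgroup of $K$ of $\nu$-power index, equal to $K$ outside $S_\chi\setminus S$. Its residual Galois representation is $\rhobar\chi$. For $\chi\ne1$, Proposition~\ref{prop:lift} thus writes $H_\chi$ as a quotient of a module $L\subset\bigoplus\Pi_{j,\bar v}^{\tK_{\bar v}}$. We may assume that $L$ projects nontrivially to each summand.

Let $\tT$ be the image of $\tT^{S_\chi}$ in $\End(L)$. It is a local subring of $\prod_j\overline\ZZ_p$, finite over $\OO$, and it maps to $\TT$. By Chebotarev's theorem the $r_{\Pi_j}$ define a continuous determinant $\widetilde D$ of $G_{F,S_\chi}$, in the sense of~\cite{Che}, with values in $\tT$.

\begin{prop}\label{prop:galois}
There is a continuous lift $\rho:G_{F,S}\to\GL_n(\TT)$ of $\rhobar$ with $\det(1-X\rho(\Frob_w))=P_w(X)$ for all $w\notin S$.
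\end{prop}
\begin{proof}
Push $\widetilde D$ to $\TT$, twist by $\chi^{-1}$, and put $\eta=\chi^{-2}$. For each $\eta\ne1$ in $\YY$ we get a determinant $D_\eta$ of $G_{F,S_\eta}$ with
$$D_\eta(1-X\Frob_w)=P_w(X)P'_w(\eta(\Frob_w)X)\qquad(w\notin S_\eta).$$
For $g\in G_F$ with $\eta(g)\ne1$, let $\Phi_{g,\eta}\in\TT[X,Y]$ be the polynomial of degree at most $\nu-2$ in $Y$ such that $\Phi_{g,\eta}(X,\eta(g)^j)=D_{\eta^j}(1-Xg)$ for $0<j<\nu$. It is locally constant in $g$ and depends only on the image of $g$ in $G_{F,S_\eta}$. For $g=\Frob_w$ it equals $P_w(X)P'_w(YX)$. By Chebotarev's theorem it is independent of $\eta$, and it has the form $P_g(X)P'_g(YX)$, with factors of degree $n$ and constant term $1$.

We claim that it depends only on the image of $g$ in $G_{F,S}$. Let $g_1,g_2$ have the same image, with $\eta_i(g_i)\ne1$. Choose $\theta\ne1$ with $S_\theta\cap S_{\eta_i}=S$ for both $i$, and $x\in G_{F,S_\theta}$ above the common image with $\theta(x)\ne1$. The maximal extensions unramified outside $S_\theta$ and outside $S_{\eta_i}$ meet in the one unramified outside $S$. So some $h_i\in G_F$ maps to $x$ and has the same image as $g_i$ in $G_{F,S_{\eta_i}}$. Then $\Phi_{g_i,\eta_i}=\Phi_{h_i,\eta_i}=\Phi_{h_i,\theta}=\Phi_{x,\theta}$, proving the claim.

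Thus $P_g$ and $P'_g$ are continuous functions on $G_{F,S}$, with values $P_w$ and $P'_w$ at $\Frob_w$ for every $w\notin S$. Fix $\eta\ne1$. By density,
$$D_\eta(1-Xg)=P_g(X)P'_g(\eta(g)X)$$
for all $g$. By Amitsur's formula, $D_\eta$ therefore factors through the quotient $G_{F,S}\times\mu_\nu$ of $G_{F,S_\eta}$. The group algebra of this quotient is a product of $\nu$ copies of $\TT[G_{F,S}]$. So by Lemma 2.2 of~\cite{Che} there are determinants $D^{(j)}$ of $G_{F,S}$ with
$$P_g(X)P'_g(\zeta X)=\prod_{j\bmod\nu}D^{(j)}(1-\zeta^jXg)\qquad(\zeta\in\mu_\nu).$$
Taking $g=1$ and reducing modulo $\mm$, we see that $D^{(0)}$ and $D^{(1)}$ have dimension $n$ and the others dimension $0$. Averaging over $\zeta$ gives $P_g(X)=D^{(0)}(1-Xg)$. As $\rhobar$ is absolutely irreducible, $D^{(0)}$ comes from a representation (\cite{Che}, Theorem 2.22).
\end{proof}

Now fix $\chi\in\YY$ with $\zeta=\chi(\Frob_v)\ne1$, and let $\Pi$ be one of the corresponding $\Pi_j$.

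\begin{lemma}\label{lem:local}
We have $r_\Pi|_{G_{F_v}}=r^+\oplus r^-$, where $r^\pm$ has dimension $n$ and the eigenvalues of Frobenius lifts on $r^\pm$ have type $\zeta^{\pm1}$. The representation $\pi(r^+)$ is irreducible. The part of $(\Pi_{\bar v})_U$ on which the eigenvalues of $z$ have type $\zeta^{-n}$ is, as a representation of $\GL_n(F_v)$, a sum of copies of $\pi(r^+)$.
\end{lemma}
\begin{proof}
No constituent of $\rhobar_v\chi$ is a Tate twist of a constituent of $\rhobar_v'\chi^{-1}$, since their types differ. By local duality and the Euler characteristic formula there are no extensions between them in either direction. This gives the decomposition.

By (C), $\pi(r^+)$ is essentially tempered, and so irreducible. If $\bar v$ does not split, conjugate duality exchanges the two summands of the parameter, as it inverts types. So in all cases the tempered parameter of $\Pi_{\bar v}$ comes from $M$. Hence $\Pi_{\bar v}$ is a summand of an unnormalized induction $\Ind_P^\tG\tau$. Here $\tau=\pi(r^+)$ if $\bar v$ does not split, and otherwise $\tau$ is the product of $\pi(r^+)$ with an irreducible representation of $\GL_n(F_{v^c})$. The normalizations agree because $\delta_P=|\det|^{-n}$ on $\GL_n(F_v)$.

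By the geometric lemma, the Jacquet module of this induction surjects onto $\tau$. For each constituent of the kernel, the cuspidal support on $\GL_n(F_v)$ takes $n-a$ dimensions from $r^+$ and $a$ dimensions from $r^-$, for some $1\le a\le n$, up to powers of $|\cdot|^{1/2}$. The eigenvalue of $z$ on it has type $\zeta^{2a-n}$. This differs from the type $\zeta^{-n}$ found on $\tau$.
\end{proof}

Let $R_v$ be the universal lifting ring of $\rhobar_v$, and $\HH(K_v)$ the Hecke algebra of $\GL_n(F_v)$ over $\OO$ at level $K_v$. In the following theorem $S$ is again any set as in the introduction.

\begin{thm}\label{thm:lattice}
Suppose that $K_p\equiv1$ modulo $p^m\ge3$ and that $p^m\Lambda=0$. Let $\TT$ be the image of $\TT^S$ in the endomorphisms of $H=H^*(X_K,\Lambda)_\mm\ne0$.
\begin{enumerate}
\item There is a lift $\rho:G_{F,S}\to\GL_n(\TT)$ of $\rhobar$ with $\det(1-X\rho(\Frob_w))=P_w(X)$ for all $w\notin S$.
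\item Let $v\nmid p$, and let $R_v$ act on $H$ through $\rho$. There are lifts $\rho_1,\dots,\rho_s$ of $\rhobar_v$ to $\overline\ZZ_p$, with each $\pi(\rho_j)$ irreducible, such that $H$ is a quotient of an $R_v\otimes_\OO\HH(K_v)$-submodule of
$$\bigoplus_j\pi(\rho_j)^{K_v}$$
that is finitely generated over $\OO$. Here $R_v$ acts on the $j$th summand through $\rho_j$.
\end{enumerate}
\end{thm}
\begin{proof}
First keep our assumptions on $S$. Then (1) is Proposition~\ref{prop:galois}. For (2) we adapt an argument from section 3.2 of~\cite{CN}.

Let $\EE$ be the largest Cayley--Hamilton quotient of $\tT[G_{F,S_\chi}]$ for $\widetilde D$. Each $r_{\Pi_j}$ factors through $\EE$. So does $\rho\chi$, since $\rho\chi\oplus\rho'\chi^{-1}$ has determinant $\widetilde D\otimes\TT$. By Hensel's lemma, the characteristic polynomial of a Frobenius lift $\phi\in G_{F_v}$ is a product of two coprime factors, with roots of type $\zeta$ and $\zeta^{-1}$. Let $e\in\tT[\phi]\subset\EE$ be the idempotent that projects to type $\zeta$. It acts as $1$ in $\rho\chi$, and as the projector onto $r_j^+$ in $r_{\Pi_j}$.

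By Lemma 2.4 and Theorem 2.22 of~\cite{Che}, $e\EE e\cong M_n(\tT)$. The representation $\rho\chi$ gives an algebra map $M_n(\tT)\to M_n(\TT)$ taking $ege$ to $\rho\chi(g)$. This map is conjugate to the one induced by $\tT\to\TT$. In particular $\tT\to\TT$ is onto, since its image contains the coefficients of the $P_w$. We may therefore choose the isomorphism $e\EE e\cong M_n(\tT)$ so that the two maps agree.

On $G_{F_v}$, the map $g\mapsto ege\in M_n(\tT)$ specializes at each $j$ to $r_j^+$. As $\tT\subset\prod_j\overline\ZZ_p$, it is a continuous representation. Its twist by $\chi^{-1}$ defines a map $R_v\to\tT$ lifting $R_v\to\TT$, with specializations $\rho_j\cong r_j^+\chi^{-1}$.

The eigenvalues of $z$ on $H_\chi$ have type $\zeta^{-n}$. So $H_\chi$ is a quotient of the direct summand of $L$ on which the eigenvalues of $z$ are units of that type. On this summand the action of $\HH_M^+$ extends to $\HH_M$. By \eqref{eq:jacquet} and Lemma~\ref{lem:local}, it embeds in a finite sum of copies of the $\pi(r_j^+)^{K_v}$, compatibly with $\tT$ and $\HH(K_v)$. Twisting by $\chi^{-1}$ proves (2).

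For general $S$, apply this to a suitable $S'\supset S$. At each $w\in S'\setminus S$, part (2) shows that $\rho$ is unramified and that $\det(1-X\rho(\Frob_w))$ acts as $P_w(X)$. Hence neither $H$ nor $\TT$ changes in passing from $S'$ to $S$.
\end{proof}

\section{Constituents, conductors and extension classes}

We return to arbitrary $K$ and $\sigma$. The following remark reduces us to the previous section.

\begin{lemma}\label{lem:HS}
Let $K'$ be a normal open subgroup of $K$ acting trivially on $\sigma$. Then $H^*(X_K,\sigma)$ has a filtration with $d$ steps whose graded pieces are subquotients of finite sums of copies of $H^*(X_{K'},k)$. This is compatible with the Hecke operators at places where $K'$ and $K$ agree.
\end{lemma}
\begin{proof}
Use the Hochschild--Serre spectral sequence and the equality $\dim X_K=d-1$.
\end{proof}

In particular, localization at $\mm$ is unaffected by enlarging $S$, and $\rhobar$ is unramified outside $S$.

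\begin{cor}\label{cor:JH}
For $v\nmid p$, every constituent $\pi$ of $H(K^v,\sigma)_\mm$ is a constituent of $\pibar(\rhobar_v)$.
\end{cor}
\begin{proof}
Let $J$ be a principal congruence subgroup of positive level with $\pi^J\ne0$. Taking $J$-invariants is exact, and the simple $\HH(J)\otimes\overline k$-module $\pi^J$ determines $\pi$. It occurs in $H^*(X_{K^vJ},\sigma)_\mm$. By Lemma~\ref{lem:HS} and Theorem~\ref{thm:lattice}, it occurs in the reduction of a lattice in some $\pi(\rho_j)^J$, and hence in the reduction of every such lattice. So $\pi$ occurs in the reduction of the distinguished lattice of $\pi(\rho_j)$, which embeds in $\pibar(\rhobar_v)$.
\end{proof}

This proves Theorem~\ref{thm:intro}(1). Since Theorem~\ref{thm:lattice} allows $p$ to divide the pro-order of $K_v$, we also get:

\begin{cor}\label{cor:conductor}
For $v\nmid p$, there is a lift $\rho$ of $\rhobar_v$ such that $\pi(\rho)$ is irreducible and has a nonzero $K_v$-fixed vector. If $K_v$ is the group of matrices with last row congruent to $(0,\dots,0,1)$ modulo $v^a$, then the Artin conductor of $\rhobar_v$ divides $v^a$.
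\end{cor}
\begin{proof}
The first claim follows from Lemma~\ref{lem:HS} and Theorem~\ref{thm:lattice}. In the situation of the second, the conductor of $\rho$ divides $v^a$ by~\cite{JPSS}. Reduction preserves the Swan conductor and cannot decrease the dimension of the inertia invariants.
\end{proof}

We turn to extension classes. Let $\Jac$ be the unnormalized Jacquet functor for the upper triangular Borel subgroup of $\GL_n(F_v)$. For $g$ in the Weil group $W_v$, with image $a\in F_v^\times$, let $t_i(g)$ be the operator $|a|^{i-n}\diag(1,\dots,a,\dots,1)$ on Jacquet modules, with $a$ in position $i$.

\begin{lemma}\label{lem:flag}
Let $\rho$ be a lift of $\rhobar_v$ with $\pi(\rho)$ irreducible. For all $g_1,\dots,g_n\in W_v$,
$$(\rho(g_1)-t_1(g_1))\cdots(\rho(g_n)-t_n(g_n))=0\quad\text{on}\quad\overline\QQ_p^{\,n}\otimes\Jac\pi(\rho).$$
\end{lemma}
\begin{proof}
The Jacquet module vanishes unless $\pi(\rho)$ is induced from a product of character twists of Steinberg representations, so assume that it is. Suppose first that the $n$ characters in $\rho^{\rm ss}$ are distinct. Then $\Jac\pi(\rho)$ is a sum of characters, indexed by the shuffles of the segments. On each, $t_1,\dots,t_n$ are the successive graded pieces of an increasing $\rho$-stable flag, and the identity follows.

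In general, ${\rm WD}(\rho)$ is obtained from its Frobenius semisimplification by multiplying Frobenius by a unipotent automorphism $u$. Let $B$ be a Borel subgroup of the automorphism group that contains $u$. A maximal torus of $B$ scales the summands of a decomposition into indecomposables. Replacing $u$ by $b\in B$ gives an algebraic family $\rho_b$ of representations of $W_v$. Twisting the Steinberg factors by the unramified characters given by the torus coordinates of $b$ gives a family $\pi_b$ of induced representations. By the geometric lemma their Jacquet modules form a vector bundle on $B$. For generic $b$ the first case applies to $\rho_b$ and $\pi_b$, so the identity holds at $b=u$.
\end{proof}

\begin{thm}\label{thm:ext}
Suppose that $K_p\equiv1$ modulo $p$ (modulo $4$ if $p=2$), let $v\nmid p$, and let $\pi$ be a subquotient of $H(K^v,k)[\mm]$.
\begin{enumerate}
\item The identity of Lemma~\ref{lem:flag} holds for $\rhobar_v$ on $k^n\otimes\Jac\pi$.
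\item If $\rhobar_v(k[W_v])$ contains a matrix whose minimal polynomial has degree $n$, then each $t_i:k[W_v]\to\End(\Jac\pi)$ factors through $\rhobar_v$.
\item If $n=2$, $p$ is odd and $\pi$ is essentially AIG, then $\pi$ embeds in $\pibar(\rhobar_v)$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $J$ be a principal congruence subgroup. For any smooth representation, the invariants of its Jacquet module under the diagonal part of $J$ are obtained from its $J$-invariants by inverting the Hecke operators of positive diagonal elements. This operation is exact on $\HH(J)$-modules. So (1) follows from Lemma~\ref{lem:flag} and Theorem~\ref{thm:lattice} at all levels $J$.

The identity extends linearly to $g_i\in k[W_v]$. Take $g_i$ in the kernel of $\rhobar_v$, and take all other $g_j$ equal to an element $x$ whose image has minimal polynomial of degree $n$. The matrices $1,\rhobar_v(x),\dots,\rhobar_v(x)^{n-1}$ are linearly independent, and the coefficient of the last is $-t_i(g_i)$. This proves (2).

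For (3), Corollary~\ref{cor:JH} shows that $\pi$ and $\pibar(\rhobar_v)$ have the same socle, so both lie in its essentially AIG envelope. By section 5.2 of~\cite{EH} and section 2 of~\cite{He1}, the envelope is multiplicity free unless $q_v\equiv1$ modulo $p$ and $\rhobar_v^{\rm ss}$ is scalar. When it is multiplicity free, Corollary~\ref{cor:JH} gives the inclusion.

In the remaining case we twist so that $\rhobar_v^{\rm ss}$ is trivial and use section 4 of~\cite{He1}. The envelope is an extension of $1\oplus1$ by $\St$, and it equals $\pibar(\rhobar_v)$ if $\rhobar_v$ is trivial. Otherwise $\pibar(\rhobar_v)$ is the nonsplit extension of $1$ by $\St$ whose Jacquet module has the extension class of $\rhobar_v$, up to a scalar. By (2), every subrepresentation of $\pi$ of length two has that class. As $\pi$ is the sum of $\St$ and such subrepresentations, we are done.
\end{proof}

\section{Level raising}

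We now assume the hypotheses of Theorem~\ref{thm:intro}(2). Fix a finite set $T$ disjoint from $S$. For $v\in T$, let $I_v$ be an unramified principal series with the supercuspidal support attached to $\rhobar_v^{\rm ss}$. Every constituent of $\pibar(\rhobar_v)$ occurs in $I_v$. We enlarge $k$ so that the $I_v$, their constituents, and the eigenvalues of the image of $\rhobar$ are defined over $k$. Let $\HH_v$ be the spherical Hecke algebra over $k$ at $v$, completed at the maximal ideal of $\rhobar_v$.

\begin{lemma}\label{lem:f}
There are nonzero elements $f_v\in\HH_v$, for $v\in T$, with the following property. Let $T'\subset T$, and let $V$ be an admissible representation of $\prod_{v\in T'}\GL_n(F_v)$ whose constituents form a proper subset of those of $\bigotimes_{v\in T'}I_v$. Then $\prod_{v\in T'}f_v$ annihilates $H^a(K_{T'},V)$ for all $a$.
\end{lemma}
\begin{proof}
Fix $v$, put $G=\GL_n(F_v)$, and let $J$ be the first congruence subgroup. The depth zero representations of $G$ over $k$ are the modules over $\HH(J)\otimes k$. This algebra is finite over its center, which is a finitely generated $k$-algebra~\cite{DHKM}. Over any algebraically closed extension of $k$, two irreducible representations with the same character of the Bernstein center have the same supercuspidal support~\cite{He2}. Let $Z$ be the completion of the center at the character of $I_v$, and $\HH$ the corresponding completion of $\HH(J)\otimes k$.

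Let $\widehat I$ be the principal series over $A=k[[x_1,\dots,x_n]]$ induced from the universal unramified deformation of the character defining $I_v$. Over an algebraic closure $\Omega$ of the fraction field of $A$ it is irreducible~\cite{Vig}. So $Z$ acts on it through a map $Z\to A$, and $\widehat I^J\otimes_A\Omega$ is the only simple $\HH\otimes_Z\Omega$-module.

For each constituent $\pi$ of $I_v$, choose an idempotent $e_\pi\in\HH$ that is nonzero on $\pi^J$ and zero on the other simple modules. It is nonzero on $\widehat I^J$. Hence the finite $Z$-algebra $\HH/\HH e_\pi\HH$ vanishes after tensoring with $\Omega$, and some element of $Z\cap\HH e_\pi\HH$ has nonzero image in $A$. Let $z_v$ be a product of such elements, one for each $\pi$. The action of the center on $k[G/K_v]$ gives a map $Z\to\HH_v$, and we let $f_v$ be the image of $z_v$. It is nonzero because it acts nontrivially on $\widehat I^{K_v}$.

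If $\bigotimes\pi_v$ does not occur in $V$, then $\bigotimes e_{\pi_v}$ kills $V$, and so does $\prod z_v$. The center acts on $H^a(K_{T'},V)=\Ext^a(\bigotimes k[\GL_n(F_v)/K_v],V)$ in the same way through either variable, which proves the lemma.
\end{proof}

We use the Taylor--Wiles places of Thorne~\cite{Tho}; see~\cite{MT} for the present setting. These are places $w$ with $q_w\equiv1$ modulo $p^N$ and $\rhobar(\Frob_w)$ semisimple, together with an eigenvalue $\alpha_w$, say of multiplicity $m_w$. At $w$ one allows the lifts $\psi\oplus\psi'$ in which $\psi$ lifts the $\alpha_w$-eigenspace, inertia acts on $\psi$ by scalars, and $\psi'$ is unramified. The tangent space of this condition contains the unramified classes with codimension one.

Put $\Sigma=S\cup T$ and $h=\dim H^1(G_{F,\Sigma},\ad\rhobar(1))$. By adequacy, for each $N\ge1$ there is a set $Q=Q_N$ of $h$ such places, disjoint from $\Sigma$, such that no nonzero class in this group satisfies the dual local conditions at $Q$ (see the proof of Proposition 4.4 of~\cite{Tho}). Let $R_Q$ be the mod $p$ ring, over $k$, of deformations that are unramified outside $S\cup Q$ and of the above form at $Q$. Framing at $\Sigma$ gives a power series ring $R_Q[[u]]$, where $u$ stands for $n^2|\Sigma|-1$ variables. By the Greenberg--Wiles formula, in which each place of $Q$ contributes $1$ and each complex place $-n^2$, the ring $R_Q[[u]]$ is a quotient of
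$$R_\infty=\Bigl(\widehat\bigotimes_{v\in S}(R_v\otimes k)\ \widehat\otimes\ \widehat\bigotimes_{v\in T}R_v^{\rm ur}\Bigr)[[X_1,\dots,X_{h-d}]].$$
Here $R_v^{\rm ur}$ is the ring of unramified lifts over $k$, a power series ring in $n^2$ variables.

The dimension of $R_v\otimes k$ is $n^2$ for $v\nmid p$ by~\cite{Sho}, and $n^2+n^2[F_v:\QQ_p]$ for $v\mid p$ by~\cite{BIP}. The characteristic polynomial of Frobenius gives a flat local map $\HH_v\to R_v^{\rm ur}$, so $f_v$ is nonzero in $R_v^{\rm ur}$. Therefore, for any $E\subset T$,
\begin{equation}\label{eq:dim}
\dim R_\infty/(f_v:v\in E)\le n^2|\Sigma|+h+d-|E|.
\end{equation}

Let $K_0(Q)\subset K$ be parahoric of type $(m_w,n-m_w)$ at each $w\in Q$. The determinants of the first blocks give a surjection $K_0(Q)\to\Delta\cong(\ZZ/p^N)^h$, with kernel $K_1(Q)$. At the levels between these two groups we have commuting operators $U_{w,i}$, for $1\le i\le m_w$, attached to $\diag(\varpi_w1_i,1_{n-i})$. They commute with $\Delta$ and with change of level. We write a subscript $\mm_Q$ for localization at $\mm$ and at the elements $U_{w,i}-\binom{m_w}{i}\alpha_w^i$. Fix a normal open subgroup $K'$ of $K$, differing from $K$ only at $p$, that is congruent to $1$ modulo $p$ and acts trivially on $\sigma$.

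\begin{lemma}\label{lem:TW}
\begin{enumerate}
\item There is an isomorphism $H^*(X_{K_0(Q)},\sigma)_{\mm_Q}\cong H^*(X_K,\sigma)_\mm$, compatible with Hecke operators away from $Q$ and $p$. The same holds after shrinking $K_T$.
\item The image of $\TT^{S\cup Q}[\Delta]$ in the endomorphisms of $H^*(X_{K'_1(Q)},k)_{\mm_Q}$ is a quotient of $R_Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) we treat one place $w$ at a time, and write $m=m_w$. Let $V$ be the cohomology with Iwahori level at $w$, localized at $\mm$. As $q_w\equiv1$ modulo $p$, the Iwahori--Hecke algebra is $k[x_1^{\pm1},\dots,x_n^{\pm1}]\rtimes{\mathfrak S}_n$. As $p>n$, the cohomology groups at the maximal and parahoric levels are the invariants in $V$ of ${\mathfrak S}_n$ and ${\mathfrak S}_m\times{\mathfrak S}_{n-m}$. On the latter, $U_{w,i}$ is the $i$th elementary symmetric function of $x_1,\dots,x_m$.

By Theorem~\ref{thm:lattice} and Lemma~\ref{lem:HS}, each system of eigenvalues of the $x_i$ is an ordering of the eigenvalues of $\rhobar(\Frob_w)$. Let $V_\alpha$ be the summand on which $x_1,\dots,x_m$ all have eigenvalue $\alpha_w$. Then $V=\Ind_{{\mathfrak S}_m\times{\mathfrak S}_{n-m}}^{{\mathfrak S}_n}V_\alpha$, and taking invariants gives (1).

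For (2), any lift $\rho$ of $\rhobar_w$ splits as $\psi\oplus\psi'$ with $\psi$ lifting the $\alpha_w$-eigenspace, since $q_w\equiv1$ modulo $p$. Let $e\in M_n(R_w)$ be the projector onto $\psi$. Suppose that $\pi(\rho)$ is irreducible. It is then induced from $\pi(\psi)\otimes\pi(\psi')$, up to unramified twists. By the analogue of \eqref{eq:jacquet} and the geometric lemma, the localization at $\mm_Q$ of its $K_1(Q)_w$-invariants lies in the piece $\pi(\psi)\otimes\pi(\psi')$ of its Jacquet module.

If this localization is nonzero, then $\pi(\psi')$ is spherical, and $\pi(\psi)$ is the twist of a spherical representation by the character through which $\Delta$ acts. So for $g$ in inertia, with image $\langle g\rangle\in\Delta$, the identity
$$\rho(g)=1+(\langle g\rangle-1)e$$
holds on it. By Theorem~\ref{thm:lattice} the identity holds on cohomology, and we get a map from $R_Q$ to the Hecke algebra. Taking traces shows that its image contains $\Delta$, as $p\nmid m_w$.
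\end{proof}

\begin{thm}\label{thm:raise}
There is a set $E_T\subset T$ with $|E_T|\le2d$ such that, for each $T'\subset T\setminus E_T$, every constituent of $\bigotimes_{v\in T'}I_v$ occurs in $H(K^{T'},\sigma)_\mm$.
\end{thm}
\begin{proof}
We patch complexes, as in~\cite{CG} and~\cite{KT}. Let $S_\infty=k[[y_1,\dots,y_h]]$ and $S_j=S_\infty/(y_1^{p^j},\dots,y_h^{p^j})$, and identify $k[\Delta]$ with $S_N$. The complex $R\Gamma(X_{K_1(Q_N)},\sigma)_{\mm_Q}$ is represented by a minimal complex $C_N$ of finite free $S_N$-modules. By Lemma~\ref{lem:TW}(1), it is nonzero, lies in degrees $[0,d-1]$, and has ranks independent of $N$. For $j\le N$, the module $H_{N,j}=H^*(C_N\otimes S_j)$ is the localized cohomology of the cover of $X_{K_0(Q_N)}$ with group $\Delta/p^j$.

Let $B_{N,j}$ be the image of $\TT^{S\cup Q}[\Delta]$ in $\End(\bigoplus_{i\le j}H_{N,i})$. It is a finite local $S_j$-algebra, and it contains elements $f_v$ for $v\in T$. Apply Lemma~\ref{lem:HS} to the normal subgroup $K'_1(Q)$ of each intermediate level; the spectral sequence is also compatible with $\Delta$ and the $U_{w,i}$. With Lemma~\ref{lem:TW}(2), this gives an ideal $J_{N,j}$ with $J_{N,j}^d=0$ such that $B_{N,j}/J_{N,j}$ is a quotient of $R_Q$. We get a surjection
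$$R_\infty\to(B_{N,j}/J_{N,j})[[u]]/(u)^j$$
taking $f_v$ to $f_v$.

For fixed $j$, the complex $C_N\otimes S_j$, the ring $B_{N,j}$ with its action, the ideal, the elements $f_v$ and the surjection range over finitely many isomorphism classes. A diagonal argument produces a system that is compatible as $j$ varies. In the limit we obtain:
\begin{itemize}
\item a nonzero minimal complex $C_\infty$ of finite free $S_\infty$-modules in degrees $[0,d-1]$;
\item a commutative $S_\infty$-algebra $B_\infty$ acting on $H^*(C_\infty)$, with a nilpotent ideal $J_\infty$;
\item a surjection $R_\infty\to(B_\infty/J_\infty)[[u]]$ taking $f_v$ to $f_v$.
\end{itemize}

By Lemma 6.2 of~\cite{CG}, the support of $H^*(C_\infty)$ has codimension at most $d-1$ in ${\rm Spec}\,S_\infty$. The image of $B_\infty$ in $\End_{S_\infty}(H^*(C_\infty))$ is finite over $S_\infty$ and has the same support. So $B_\infty$ has a prime ${\mathfrak p}$ with $\dim B_\infty/{\mathfrak p}\ge h-d+1$. Let $E_T$ be the set of $v\in T$ with $f_v\in{\mathfrak p}$. Then $(B_\infty/{\mathfrak p})[[u]]$ is a quotient of $R_\infty/(f_v:v\in E_T)$, and \eqref{eq:dim} gives
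$$(h-d+1)+(n^2|\Sigma|-1)\le n^2|\Sigma|+h+d-|E_T|.$$
Thus $|E_T|\le2d$.

Let $T'\subset T\setminus E_T$ and $f=\prod_{v\in T'}f_v$. Suppose that a constituent $\pi$ of $\bigotimes_{v\in T'}I_v$ does not occur in $H(K^{T'},\sigma)_\mm$. By Lemma~\ref{lem:TW}(1) it does not occur in the localized cohomology at level $K_0(Q_N)$ away from $T'$. Nor does it occur for the cover with group $\Delta/p^j$, since $S_j$ is an iterated extension of trivial $\Delta$-modules.

By Corollary~\ref{cor:JH}, Lemma~\ref{lem:f} applies to the localized cohomology of this cover with infinite level at $T'$. The Hochschild--Serre spectral sequence for $K_{T'}$ is equivariant for the spherical Hecke algebra at $T'$ (\cite{NT}, section 2). Hence $f^d$ kills every $H_{N,j}$, and $f^d=0$ in $B_\infty$. This is impossible, since $f\notin{\mathfrak p}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}(2)]
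The sets $E$ of at most $2d=n^2[F:\QQ]$ places form a compact space in the product topology. For each finite $T$ disjoint from $S$, consider those $E$ for which $E\cap T$ has the property of $E_T$ in Theorem~\ref{thm:raise}. They form a nonempty closed subset, which shrinks as $T$ grows. So some $E$ lies in all of these subsets. For $T$ disjoint from $S\cup E$, every constituent of $\bigotimes_{v\in T}\pibar(\rhobar_v)$ then occurs in $H(K^T,\sigma)[\mm]$. Corollary~\ref{cor:JH} gives the opposite inclusion.
\end{proof}

\end{document}
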